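# Hyperkähler fourfolds with b₂ ≥ 5 are of K3^[2] or generalized Kummer type

Claude

*Autonomous unpublished manuscript*

## Introduction

A *hyperkähler manifold* is a simply connected compact Kähler manifold whose holomorphic 2-forms are spanned by a symplectic form σ. Two deformation types are known in dimension four: Hilbert squares of K3 surfaces (K3^[2] type) and generalized Kummer fourfolds (Kum₂ type). Kawatani [Ka], following Namikawa, studied two crepant resolutions of quotients of Fano varieties of lines and found exactly these two types again. We prove that, apart from two low values of b₂, no construction can give anything else.

**Theorem.** *Let X be a hyperkähler fourfold with a nonzero class l ∈ H²(X,ℚ) such that ∫l⁴ = 0. Then X is of K3^[2] or Kum₂ deformation type. In particular, this holds if b₂(X) ≥ 5, or if X has a Lagrangian fibration.*

For b₂ ≥ 5 the class l exists by Meyer's theorem. The theorem says nothing about b₂ = 3, or about b₂ = 4 with anisotropic Beauville–Bogomolov form.

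**Previous results.**

- Guan [Gu] showed that b₂ = 23 or b₂ ≤ 8, and bounded b₃.
- Debarre, Huybrechts, Macrì and Voisin [DHMV] proved that X is of K3^[2] type if it has integral classes with ∫l⁴ = 0 and ∫l²m² = 2.
- Engel and Mauri [EM], and independently OpenAI, proved the SYZ conjecture: a nontrivial nef isotropic line bundle defines a Lagrangian fibration.
- The preprint [P1] proves that b₂ = 23 implies K3^[2] type.

What is new is the range b₂ ≤ 8. In the presence of an isotropic class, we exclude every entry of Guan's list in this range except (b₂,b₃) = (7,8), and we show that this entry forces Kummer type. The case b₂ = 23 also follows from our argument.

**Method.** We restrict a Lagrangian fibration X → ℙ² to a general line, as in [P1, P2]. Topology bounds the number of singular fibres from below (§1). Paramodular cusp forms and Wronskians of theta functions bound it from above (§2). Together these force the fibres to have polarization (1,1) or (1,3) (§3). In the second case we place a birational model of X in an irreducible family of sextuple covers of ℙ²×ℙ² (§4).

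## 1. The fibration over a general line

### Numerical invariants

Put b = b₂(X) ≥ 4 and κ = b₃(X)/4, and set

N = 252 − χ_top(X)/12 = 248 − b + κ.

Rescale the Beauville–Bogomolov form q by a positive real number so that ∫α⁴ = 3q(α)². The Hitchin–Sawon and Riemann–Roch formulas give

(1) ∫c₂α² = 2√N·q(α), and q(α)²/8 + √N·q(α)/12 ∈ ℤ for α ∈ H²(X,ℤ).

See [DHMV, §§2, 4], where N = 288A_X. By [Gu], either (b,κ) = (23,0), or b = 4, 5, 6, 7, 8 with κ ≤ 15, 9, 4, 2, 0 respectively. So N = 225 or 240 ≤ N ≤ 259.

### Models

Let l be primitive and isotropic. By [EM], [Ma] and [HX], we can deform (X,±l) so that X is projective of Picard number two and has a Lagrangian fibration f: X → B = ℙ². By [KV], l = c₁(f\*𝒪(1)). We call a very general such deformation a *model* of l.

Its transcendental Hodge structure Tr ⊂ H²(X,ℚ) is irreducible. If b ≥ 5, then End(Tr) = ℚ. In that case we may also prescribe NS(X)_ℚ = ⟨l,m⟩ for any m with q(l,m) ≠ 0, as in the proof of [DHMV, Theorem 3.1].

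Let Δ be the discriminant, B₀ = B∖Δ, and F a smooth fibre. We use two theorems of Matsushita [Ma]: Rⁱf_\*𝒪 = Ω_Bⁱ, and the monodromy invariants in H²(F) have rank one. These invariants give a polarization ψ of type (1,d) on V = H₁(F,ℤ). Choose θ ∈ NS(X)_ℚ restricting to ψ.

Use ψ to embed V in its dual V\*, and put K = V\*/V ≅ (ℤ/d)². If m² | d, the lattice

V_m = V + (d/m)V\*

has type (1,d/m²) and is preserved by Sp(V,ψ).

A primitive v ∈ V has *divisibility* e if ψ(v,V) = eℤ; then e | d. Its *primitive transvection* is t_v(x) = x + ψ(x,v)v/e, with the sign convention of a positive Dehn twist.

### Singular fibres

A vertical prime divisor is orthogonal to l, hence proportional to l. By Zariski's lemma it is the whole preimage of its image. There are no multiple fibres in codimension one, by [KV] or [KOS]. So the fibre X_x over a general point x of any component of Δ is reduced.

By Hwang–Oguiso [HO], X_x is of type I, II, III or IV. The Hamiltonian vector fields generate a group G, the identity component of the Néron model, with Lie algebra Ω_{B,x}. It acts freely on the smooth locus of X_x. The critical locus consists of elliptic curves E, which are G-orbits. Transversally to E, the singularity is that of the corresponding Kodaira fibre. Let T be the local monodromy.

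**Type I.** The fibre is a cycle of k elliptic ruled surfaces, and T = t_v^k. There are k critical curves. Each has H₁(E) = v^⊥/v, so θ·E = d/e, where e is the divisibility of v.

**Types II, III, IV.** There is one critical curve, with transversal Milnor number μ = 2, 3, 4. The fibre is a bundle of Kodaira curves over E. The monodromy fixes a saturated rank two lattice V″ and acts by Kodaira's matrix on V′ = V″^⊥.

Let a be the degree of ψ on V′, and let p = [V : V′⊕V″]. Then p divides both a and det(1−T|V′) = μ−1. Since H₁(G) = V″ and H₁(E) = V/V′, the stabilizer of a point of E has p components. These permute the components of the Kodaira curve freely. Hence X_x has (μ−1)/p components. As ψ has degree pd/a on V″, we get θ·E = d/a.

In all cases H₁(X_x,ℤ) is torsion free and H¹(X_x,ℤ) = (V\*)^T. We attach to X_x a list of divisors of d, called its *cusps*:

| fibre | cusps |
|---|---|
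| type I | e, repeated k times |
| type II, III or IV with p = 1 | a, repeated μ times |
| type III or IV with p > 1 | a and a/p |

In each row, the number of cusps is rank(T−1) + #components − 1. Also, the sum of d/e over the cusps e is the θ-degree of the critical scheme.

Fix a general line ℓ ⊂ B and put Y = f⁻¹(ℓ). Let n_e be the total number of cusps equal to e over ℓ, and put **D = Σ n_e**.

**Proposition 1.** *The map H²(X,ℤ) → H²(Y,ℤ) is a primitive embedding of free groups, of corank r = D − b − 6. Moreover D ≥ κ + 7, and*

(2) Σ n_e/e = 2√(N/d).

*In particular Nd is a square.*

*Proof.* For every prime p, the group H²(X,Y;𝔽_p) is dual to H⁶(X∖Y,𝔽_p) = H²(ℂ²,R⁴f_\*𝔽_p). The trace map R⁴f_\*𝔽_p → 𝔽_p has kernel supported on a curve and cokernel supported on a finite set. So this group is zero by Artin vanishing. Thus H¹(Y,𝔽_p) = 0 and H²(X,𝔽_p) injects into H²(Y,𝔽_p), which gives the primitive embedding.

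The Leray spectral sequence gives

b₂(Y) = 2 + (Σ rank(T−1) − 8) + Σ(#components − 1) = D − 6.

All fibres of Y have Euler characteristic zero, and h^{3,0}(Y) = h⁰(𝒪_ℓ(1)) = 2. Hence h^{2,1}(Y) = D − 7.

By the Looijenga–Lunts–Verbitsky action, all nonzero isotropic classes have the same rank as operators on H³(X). For σ this rank is 2κ. Multiplication by l factors through H³(Y), so the image of H³(X) there has dimension at least 2κ. It has types (2,1) and (1,2), so D − 7 ≥ κ.

Finally, the sequence 0 → f\*Ω_B → T_Y → f\*T_ℓ is exact on Y, and its last cokernel is a line bundle on the critical scheme. So c₂(X)|_Y = c₂(Y) is the class of that scheme, and ∫c₂lθ = dΣn_e/e. From ∫l²θ² = 2d we get q(l,θ) = √d. Now (1) gives (2). ∎

Formula (2) is a form of Sawon's discriminant formula [Sa].

**Proposition 2.** *The very general fibre F has Picard number one, and r ≥ 1. Thus D ≥ b + 7.*

*Proof.* Suppose first that f is isotrivial. The monodromy group Γ is then finite. It is generated by elements T acting on Lie F with eigenvalues (1,ζ), where ζ has order 3, 4 or 6. It acts irreducibly on Lie F, since its invariants in H²(F) have rank one. The sum of the conjugates of one such T therefore acts by a non-real scalar. So ℚ(ζ) acts on the variation V_ℚ, and hence on Tr = W₂H¹(B₀,V_ℚ). This is impossible if b ≥ 5.

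Let b = 4. The order of Γ ⊂ GL₂(ℚ(ζ)) involves only the primes 2 and 3. Modulo any other prime, V becomes the sum of two non-isomorphic dual irreducible representations, so ψ stays nondegenerate. Since Nd is a square and N ≥ 244, we get N = 256, and d is a square. Pass to the principally polarized lattice V_{√d}. There a = p = 1, so each T splits the surface as a polarized product. Such a splitting is unique, so Γ is reducible, a contradiction.

By Bakker's theorem [Ba], the period map is therefore generically finite. Monodromy acts on NS(F) through a finite group, with invariants of rank one. If ρ(F) > 1, some T of finite order acts nontrivially. Its eigenvalues on H²(F) are 1, ζ and ζ⁻¹, so ρ(F) ≥ 3. Such surfaces lie on countably many curves in moduli, a contradiction.

Now suppose r = 0. Blow up a very general F to obtain a pencil X̃ → ℙ¹ of threefolds Y_t. The summand H¹(F)(−1) of H³(X̃) restricts to zero on the general Y_t, because V has no invariants. Over the smooth locus P° of the pencil it therefore maps to H¹(P°)⊗H²(Y). This has weight 4, so the map is zero.

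The summand thus comes from H¹ of resolutions of the special Y_t, so one of these has H¹ ≠ 0. Then V has a nonzero fixed part along some line through f(F). Since F is simple, the period map is constant on that line. This contradicts generic finiteness. ∎

Call a prime p *good* if it divides no e with n_e > 0. Put Λ₀ = l^⊥/ℤl, with the form (x,y) = q(x,y)/√d.

**Lemma 3.** *Let p be good.*

*(a) The p-part K_p of K is constant. It acts on X by automorphisms that are trivial on H², and the action is free outside finitely many fibres.*

*(b) The form ( , ) is p-integral on Λ₀. Its radical modulo p has dimension at most r, and less than r if p is odd.*

*Proof.* At each general singular fibre, V⊗ℤ_p is the orthogonal sum of a unimodular plane containing the image of T−1 and a plane fixed by T. So K_p has trivial local monodromy and is constant. It lies in G and acts freely on the critical curves. Its translations are birational maps of X acting trivially on H², so they are automorphisms. This proves (a).

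For (b), let Λ be the group of classes in H²(Y,ℤ) that vanish on F, taken modulo l. The form extends to Λ as d⁻¹∫_Y xyθ. Let j: ℓ₀ = ℓ∖Δ → ℓ. The classes that vanish on every fibre form the subgroup P = H¹(ℓ,j_\*V\*) of Λ. We have Λ₀ ⊂ P, because Tr restricts to zero on Lagrangian subvarieties and H²(X_x,ℤ) is torsion free.

The sequence 0 → j_\*V → j_\*V\* → K_p → 0 is exact after tensoring with ℤ_p, and H¹(ℓ,K_p) = 0. So P⊗ℤ_p is H¹(ℓ,j_\*V)⊗ℤ_p modulo torsion. By Poincaré duality on ℓ₀, this equals Hom(P⁺,ℤ_p). Here P⁺ ⊂ H¹(ℓ₀,V\*) consists of the classes that are torsion near each puncture.

Restriction maps Λ onto P⁺. Indeed, a multiple of any class in P⁺ extends to Y, and the obstruction to extending lies in the torsion-free group ⊕H₃(X_x,ℤ). Hence x ↦ (x,·) maps P to Hom(Λ,ℤ_p) and is injective modulo p.

So the radical of Λ₀/p embeds in Hom(Λ/Λ₀,𝔽_p). Its image is invariant under the monodromy obtained by moving ℓ. Since h^{2,0}(Y) = 1, the rank r lattice Λ/Λ₀ is of type (1,1), so this monodromy is finite. It is nontrivial by the global invariant cycle theorem, applied to the universal family of threefolds Y, which is a ℙ¹-bundle over X. By Minkowski's lemma it stays nontrivial modulo an odd prime. ∎

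**Corollary 4.** *If 3 ∤ Nd, then D ≥ 2b + 5.*

*Proof.* The prime 3 is good. For x ∈ Λ₀ and u = (x,x), formula (1) says du²/8 + √(Nd)·u/12 ∈ ℤ. Hence 3 | u. The radical modulo 3 is then all of Λ₀/3, so r > b − 2. ∎

## 2. Modular inequalities

Let ω be the Hodge bundle on Siegel space. For primitive v, choose the coordinate τ in which t_v is τ ↦ τ+1, and put Q = exp(2πiτ). Adding the divisor Q = 0 gives the partial compactification at the cusp v, over which ω has its canonical extension. The bundle of Néron differentials of f is T_B, since Lie G = Ω_B.

The next lemma explains the table of cusps.

**Lemma 5.** *Let C ⊂ ℓ be a small disc around a point of Δ. The variation on the punctured disc is pulled back, along a map C → S to a smooth germ, from a variation on the complement of divisors {δ_j = 0} ⊂ S. Moreover:*

1. *The monodromy around a general point of δ_j = 0 is a primitive transvection, say of divisibility e_j.*
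2. *The cusps of the fibre are the e_j, each repeated ord_C(δ_j) times.*
3. *The Hodge bundle has a frame that generates the canonical extension at these general points and pulls back to a frame of T_B|_C.*

*Proof.* For type I, take the partial compactification.

For the other types, write H¹(F,ℚ) = H′⊕H″ according to V′⊕V″, and take a symplectic basis γ, δ of H″. The line H^{1,0}∩δ^⊥ projects to a polarized weight one variation on H′. Its minimal Weierstrass model has Kodaira type II, III or IV. Let Ω = [dx/y], and let Ξ be the multiple of [x dx/y] with ⟨Ω,Ξ⟩ = 1. Since H^{1,0} is isotropic, it has a frame

Ω + zδ,  γ + wδ + zΞ.

Let t be the coordinate on C. The Hodge norm of Ω is comparable to |t|^{−μ/12}, and that of Ξ is O(|t|^{μ/12}). The limit Hodge structure is T-invariant, so it splits along H′⊕H″. It follows that z and w are holomorphic at 0, that Im w(0) > 0, and that this frame generates the Néron differentials.

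Let S be the germ with coordinates z, w and the two coefficients of

- y² = 4x³ − g₂x − g₃, if p = 1;
- y² = x³ + a₂x² + a₄x, if p = 2;
- y² + a₁xy + a₃y = x³, if p = 3.

For p > 1, the marked torsion point glues V′ to V″, so the lattice V extends over S off the discriminant.

The same frame defines a polarized variation near the base point. Indeed, let h be the Hodge hermitian form. As the coefficients tend to zero, h(Ω,Ω) → ∞ and h(Ω,Ξ)/h(Ω,Ω) → 0, by weighted homogeneity. By Legendre's relation, the Gram determinant of the frame divided by h(Ω,Ω) then tends to 2 Im w > 0.

The discriminants are g₂³−27g₃², a₄²(a₂²−4a₄) and a₃³(a₁³−27a₃). The first has order μ on C, and its monodromy is a primitive transvection of divisibility a. In the other two cases, both irreducible factors have order one on C. The I₁ and I_p degenerations give primitive transvections of V of divisibilities a and a/p. ∎

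A *form of weight (n,k)* is a holomorphic section Φ of Symⁿω⊗(det ω)^k on Siegel space, some power of which is invariant under Sp(V,ψ).

**Proposition 6.** *Suppose that Φ = O(Q^{ν_e}) at all cusps of divisibility e, and that Φ vanishes at no surface of Picard number one. Then Σν_e n_e ≤ 3k + n.*

*Proof.* By Proposition 2 and Lemma 5, a power Φ^m pulls back to a nonzero section of Sym^{mn}T_B⊗𝒪(3km). This section vanishes on a divisor of degree mΣν_e n_e. But H⁰(ℙ², SymⁱT(−j)) = 0 for j > i. ∎

### Scalar forms

**Lemma 7.** *If d = tm², then D is bounded as follows.*

| t | D ≤ |
|---|---|
| 1, 2, 3, 4 | 30, 24, 18, 21 respectively |
| 5, 8, 9, 12 | 15 |
| 7, 10, 11, and all t ≥ 13 | 12 |
| 45, 48, 61, 62, 246, 247, 249, and 3p² for p an odd prime | 9 |

*Proof.* Using V_m, it suffices to find a paramodular cusp form of level t, of weight one third of the bound, whose divisor is a union of Humbert surfaces.

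Let ϑ_a = ϑ(τ,az), where ϑ is the odd Jacobi theta function. Gritsenko, Poor and Yuen [GPY, §8] prove that the Gritsenko lifts of the following Jacobi forms are Borcherds products, and so have such divisors:

- η^{24−3n}ϑ_{a₁}⋯ϑ_{a_n} with n ≤ 8 and Σa_i² = 2t. This has weight 12−n and index t.
- A product of three theta quarks θ_{u,v} = ϑ_uϑ_vϑ_{u+v}/η with u,v ≥ 1. This has weight 3, and each factor contributes u²+uv+v² to the index.

The lift of a cusp form is a cusp form. By [GSZ], η^c∏ϑ_{a_i} is a cusp form if c/24 + ½Σ({a_i x}−½)² > 0 for all real x. This holds for n ≤ 7, for n = 8 when (a₁,a₂) = (1,2), and for any product of quarks containing θ_{1,2}.

For t = 1, 2, 3, 4, 5, 8, 9, 12, use the lists (1²), (1⁴), (1⁶), (1⁴,2), (1⁶,2), (1⁴,2³), (1⁵,2,3), (1³,2³,3). Here exponents denote repetition.

For the third row, write 2t−5 as a sum of six positive squares. This is possible for 9, 15, 17 and every integer at least 20.

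For the last row, there are quarks of indices 3, 7, 13, 27, 28, 31, 37, 211 and 237, and θ_{1,2} has index 7. For t = 27, 45, 48, 61, 62, 75, 246, 247, 249, write t−7 respectively as

7+13, 7+31, 13+28, 27+27, 27+28, 31+37, 28+211, 3+237, 31+211.

For a prime p ≥ 7, a theorem of Hurwitz gives p² = u²+v²+w² with u,v,w > 0. Take θ_{u,u}θ_{v,v}θ_{w,w}. The cusp condition can fail only if ux, vx and wx are all ±1/3 modulo 1. This is impossible, because gcd(u,v,w) = 1 and one of u, v, w is divisible by 3. ∎

For t = 3, call this weight 6 form Φ₆. Its divisor is 6H₁, where H₁ is the locus of polarized products, and it vanishes to order exactly one at each cusp [GPY, §2].

### Vector-valued forms

**Lemma 8.**

- *If d = 2, then 3n₁ + n₂ ≤ 60.*
- *If d = 4, then 5n₁ + 4n₂ + 3n₄ ≤ 84.*
- *If d = 12, then 91n₁ + 56n₂ + 33n₃ + 31n₄ + 48n₆ + 69n₁₂ ≤ 876.*

*Proof.* Let α: V → {±1} equal 1 on the radical of ψ modulo 2, and −1 elsewhere. This is an Sp(V,ψ)-invariant semicharacter, so it defines a symmetric line bundle M. By the holomorphic Lefschetz formula, [−1] has trace (4−12)/4 = −2 on H⁰(M). So the odd sections have dimension d/2+1.

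Use a basis of classical theta series [BL, Chapter 8]. Modular transformations act on it through a finite group of constant matrices, multiplied by the automorphy factor of weight ½ and by the exponential of a quadratic form on Lie F.

Consider a cusp v of divisibility e. After a constant change of basis, the series fall into blocks of size d/e, indexed by n ∈ (e/2+ℤ)/eℤ. The blocks are the eigenspaces of translation by v/e. In linear coordinates (w,z) on Lie F that are regular at the cusp, a member of block n has the form

(3) Σ_{m≡n mod e} Q^{m²/2e} exp(mw) h_m(z),

with h_m independent of Q.

*The case d = 2.* Both sections are odd. The three nonzero elements of K have six eigenlines in H⁰(M). The product of their gradients at the origin is a form of weight (6,3). By (3), we may take ν₁ = 6/8 and ν₂ = 1/4.

If ρ(F) = 1, the curves in |M| are integral of arithmetic genus 3 and are not rational. So they have no triple point, and the form is nonzero. Proposition 6 gives the claim.

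*The cases d = 4 and d = 12.* For d = 4, take the determinant with one column for each of the three odd series. Two rows are the linear Taylor coefficients, and the last row is the cubic term. This has weight (3, 3/2+1).

For d = 12, use the seven odd series. Six rows are the coefficients of degrees 1 and 3, and the last row is the quintic term. This has weight (5, 7/2+1+6).

If ρ(F) = 1, these determinants are nonzero. Two curves in |M| cannot both have multiplicity 3, respectively 5, at the origin, since 9 > 8 and 25 > 24. Multiplicity 5, respectively 7, is excluded by the arithmetic genus d+1.

We now count the odd series in each block. The involution exchanges blocks n and −n. For even e, its trace on block 0 is half the sum of α over (v^⊥/v)⊗𝔽₂.

- If d/e is odd, this trace is −1.
- If e = 2 or 6, it is 0. Indeed, the component of v in a unimodular summand of V is 2x with α(x) = −1, and x ∈ v^⊥. So α induces a nontrivial character.

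The trace on the other self-conjugate block, n = e/2, is determined by the total trace −2. For d = 12 we obtain:

| e | least \|m\| for the seven odd series | 24·Σm²/2e |
|---|---|---|
| 12 | 0, 1, 2, 3, 4, 5, 6 | 91 |
| 6 | 0, 1, 1, 2, 2, 3, 3 | 56 |
| 4 | 0, 0, 1, 1, 1, 2, 2 | 33 |
| 3 | 1/2 four times, 3/2 three times | 31 |
| 2 | 0, 0, 0, 1, 1, 1, 1 | 24 |
| 1 | 1/2 seven times | 21 |

For e = 2, the row combination ∂_w³ − ∂_w kills all leading terms, which gains a factor Q. For e = 1, each of the two combinations (∂_w² − ¼)∂_w and (∂_w² − ¼)∂_z gains a factor Q. So the last two entries improve to 48 and 69.

For d = 4 and e = 4, 2, 1, the lists are (0,1,2), (0,1,1) and (½,½,½). The orders are 5/8, 4/8 and 3/8.

Apply these forms to the *dual* surfaces, with lattice (V\*,dψ). The Hodge bundle is unchanged. The transvection t_v is the primitive transvection of v/e ∈ V\*, which has divisibility d/e. Proposition 6, with right-hand sides 21/2 and 73/2, gives the result. ∎

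## 3. The polarization is (1,1) or (1,3)

Write d = d₀s² with d₀ squarefree. By Proposition 1, d₀ is the squarefree part of N. We always have D ≥ b+7 ≥ 11, and we use Lemma 7 throughout.

**N = 240 or 241.** Here b ≥ 7, so D ≥ 14. But d ≥ 15 gives D ≤ 12.

**N ≥ 250, N ≠ 256.** Here κ ≥ 6, so D ≥ 13. But d₀ is 7, 10 or at least 251, so D ≤ 12.

**N = 244, 246, 247, 248, 249.** Here d₀ = 61, 246, 247, 62, 249, so D ≤ 9.

**N = 256.** Here κ = 12, so D ≥ 19 and d ∈ {1,4}. If d = 1, then (2) gives D = 32 > 30. If d = 4, then (2) reads 4n₁+2n₂+n₄ = 64. Subtracting this from Lemma 8 gives D+n₂+n₄ ≤ 20. Hence n₁ ≥ 18, which contradicts (2).

**N = 242.** Here b ≥ 6, so D ≥ 13 and d ∈ {2,8}. Corollary 4 gives D ≥ 17, so d = 2. Then 2n₁+n₂ = 44 and D ≤ 24 give n₁ ≥ 20. So 3n₁+n₂ ≥ 64, contradicting Lemma 8.

**N = 245.** Level 45 shows that 3 ∤ s. Corollary 4 then gives D ≥ 13, so d = 5. From n₁+n₅/5 = 14 and D ≤ 15 we get n₅ = 0. By Lemma 3, (ℤ/5)² acts on X, freely outside finitely many fibres.

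The action has a fixed point, since χ_top(X) = 84. At that point, some nonidentity element fixes a symplectic surface. Such a surface cannot lie in a Lagrangian fibre, a contradiction.

**N = 225.** Here D ≥ 30, so d = 1, D = 30 and r = 1. By Lemma 3 and (1), Λ₀ is an even lattice with cyclic discriminant group. It is indefinite of rank 21, so it contains a hyperbolic plane U [Ni]. This gives integral classes with ∫x⁴ = 0 and ∫x²y² = 2. By [DHMV], **X is of K3^[2] type**.

**N = 243.** Here b ∈ {5,6,7}. Levels 48 and 3p² show that d ∈ {3,12}.

**Proposition 9.** *If N = 243, some primitive isotropic class has a model with d = 3.*

*Proof.* Suppose that every model has d = 12. Then 12 ≤ D ≤ 15.

In the lattice V₂ of type (1,3), the transvection t_v is the square of a primitive transvection if e ∈ {2,6}, and is primitive otherwise. Put D′ = D+n₂+n₆. By Lemma 5, the divisor of Φ₆ on B is the sum of a divisor of degree D′ and six times an effective divisor. Its degree is 18, so D′ ∈ {12,18}.

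Formula (2) reads 12n₁+6n₂+4n₃+3n₄+2n₆+n₁₂ = 108. Combining it with the definition of D′, and with Lemma 8, gives

(4) 18n₂ + 8n₃ + 9n₄ + 22n₆ + 11n₁₂ = 12D′ − 108,

(5) −2n₃ + 3n₄ + 20n₆ + 55n₁₂ ≤ 120 − 7D′.

Suppose D′ = 18. Then n₂+n₆ ≥ 3, so (4) gives n₃ ≤ 6. Next, (5) gives n₆ = n₁₂ = 0 and n₃ ≥ 3. But now (4) forces 9 | n₃, a contradiction.

So D′ = D = 12, b = 5 and r = 1. The solutions of (4) are (n₃,n₄,n₁₂) = (0,4,0) and (2,1,1), and (5) excludes the second. Thus **n₁ = 8 and n₄ = 4 in every model**. In particular, the prime 3 is good.

By Lemma 3, Λ₀⊗ℤ₃ is unimodular of rank three, so it contains a hyperbolic pair. Rational isotropic vectors are dense among the isotropic vectors of H²(X,ℚ₃). So there are primitive isotropic classes l and l′ such that q(l,l′)/√12 is a positive 3-adic unit.

Take models X of l and X′ of l′ with the same period and with NS_ℚ = ⟨l,l′⟩. Let L be the line bundle of class l. On X′, the group (ℤ/3)² acts by translations. The restriction of L to a fibre is a prime-to-3 multiple of the polarization. So lifts of the two generators to L have commutator a primitive cube root of unity ζ.

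By the Torelli theorem, (X,l) and (X′,l) have common small deformations. Automorphisms acting trivially on H² form a local system under deformation [HT], and the commutator is locally constant. So the same group acts on (X,L), with the same commutator.

This action preserves f. It therefore preserves the plane curve of degree n₁ = 8 in which each component of Δ is counted with its number of cusps equal to 1. The equation of this curve spans a one-dimensional representation in Sym⁸H⁰(L). But the commutator acts there by ζ⁸ ≠ 1, a contradiction. ∎

## 4. Polarization (1,3)

Now let N = 243 and d = 3. Formula (2) and D ≤ 18 give n₁ = 18 and n₃ = 0. So K is constant and acts on X. The cusps account for the whole divisor of Φ₆. Hence the period map avoids H₁ on B₀, and the germs S of Lemma 5 avoid its closure.

### Sextuple planes

Let Π = ℙ² carry the Heisenberg action of K ≅ (ℤ/3)². Call a finite flat map φ: F → Π of degree six *admissible* if

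- ω_F ≅ 𝒪_F, h⁰(𝒪_F) = 1 and h¹(𝒪_F) = 2;
- H¹(φ\*𝒪(k)) = 0 for all k ≠ 0.

Put H = H¹(𝒪_F). For abelian surfaces, the bundle and algebra below were studied by Casnati [Ca] and Dias [Di].

**Lemma 10.** *For admissible φ there is a canonical decomposition, compatible with families,*

φ_\*𝒪_F = 𝒪 ⊕ ℱ ⊕ 𝒩, where ℱ = H⊗Ω_Π and 𝒩 = Λ²H⊗Ω²_Π.

*The multiplication is a universal polynomial function of the cubic form c: Sym³ℱ → 𝒩 that it induces.*

*Proof.* Let τ: φ_\*𝒪 → H²(𝒪_F)⊗Ω²_Π be the duality trace. The form ⟨x,y⟩ = τ(xy) is nondegenerate, and τ(1) = 0. Let ℱ be the common kernel of τ and the algebra trace. Then ℱ^⊥ is a hyperbolic plane containing 𝒪. Let 𝒩 be its other isotropic line.

By Horrocks' theorem, ℱ = H⊗Ω_Π. Since H⁰(Sym²T_Π(−3)) = 0, the form on ℱ is the tensor product of the two wedge products.

Locally choose n ∈ 𝒩 with τ(n) = 1, and identify ℱ with its dual. For x,y ∈ ℱ we can write

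xy = ⟨Ax,y⟩ + c(x,y) + ⟨x,y⟩n,  xn = ⟨u,x⟩ + Ax,  n² = β + u,

where A is symmetric, u ∈ ℱ and β is a function. Associativity says that

(6) ⟨Ax,y⟩z + c(c(x,y),z) + ⟨x,y⟩Az

is symmetric in x and z. Taking the trace in z expresses 2A + tr(A)·id in terms of c, which determines A. The scalar component of the same identity determines u. The ℱ-component of (xn)n = xn² determines β. ∎

Suppose also that K acts on F, trivially on H, and that φ is equivariant. The space H⁰(T_Π) has no K-invariants. The space H⁰(Sym³T_Π(−3)) consists of ternary cubics, and its invariants are spanned by g₁ = x³+y³+z³ and g₂ = xyz. Therefore

c = c₁⊗g₁ + c₂⊗g₂, with binary cubics c_i ∈ Sym³H^∨⊗Λ²H.

Let h₁, h₂ be a basis of H and put x_i = h_i⊗ξ for a covector ξ on Π. The x_i span an isotropic plane, so (6) gives

⟨c(x₁,x₁),c(x₂,x₂)⟩ − ⟨c(x₁,x₂),c(x₁,x₂)⟩ = 0.

Up to a nonzero constant, the left side is Jac(g₁,g₂)(ξ) times the third transvectant (c₁,c₂)₃. Hence **(c₁,c₂)₃ = 0**.

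### An irreducible family of fourfolds

Now take H = Ω_B over B. Then c₁ and c₂ are sections of Sym³T_B(−3), that is, ternary cubics. Let 𝒞 be the variety of pairs whose third transvectant vanishes at every point of B.

This condition says that c₁∧c₂ lies in the summand S_{(5,1)}ℂ³ of Λ²Sym³ℂ³. By Rocchi [Ro, Theorem 1.3], the pencils satisfying it form the closure of the eight-dimensional orbit of the Hesse pencil. Linearly dependent pairs are limits of pairs spanning Hesse pencils. So 𝒞 is irreducible of dimension 12.

For c ∈ 𝒞, the polynomials of Lemma 10 define a commutative multiplication on

𝒜_c = 𝒪 ⊕ (Ω_B ⊠ Ω_Π) ⊕ (Ω²_B ⊠ Ω²_Π).

**Lemma 11.** *Every 𝒜_c is associative. The schemes X_c = Spec 𝒜_c form a flat projective family over 𝒞, and its general member is smooth of Kum₂ type.*

*Proof.* Take a very general Z of Kum₂ type with NS(Z) = U = ⟨l,m⟩, where l and m are isotropic. Wall divisors in Kum₂ type have divisibility greater than one [Yo], so U contains none. Hence l and m are both nef, and they define a finite map Z → B×Π of degree ∫l²m² = 6.

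Its fibres over B are admissible, by Rⁱf_\*𝒪 = Ω_Bⁱ, Kodaira vanishing and base change. The map is K-equivariant by Lemma 3. So Z ≅ X_c for some c ∈ 𝒞.

All of this persists over the three-dimensional local deformation space of (Z,l,m), giving points c_t ∈ 𝒞. The map (g,t) ↦ g·c_t, with g ∈ GL₃, has countable fibres. Indeed, each isomorphism class occurs for only countably many t, and the automorphism groups are countable. The source has dimension 12, so the image contains an open subset of 𝒞. Associativity is a Zariski closed condition, so it holds everywhere. ∎

**Lemma 12.** *There are c ∈ 𝒞 and a crepant resolution Z → X_c of Kum₂ type such that X_c and X are locally isomorphic over B₀, with the same variation V. If X has a line bundle of type (1,3) on the fibres, then X is birational to Z.*

*Proof.* A (1,3)-polarized abelian surface outside H₁ has no base points [BL, §10.1]. A level structure on K therefore gives an equivariant admissible map to Π, unique up to translation. So c₁ and c₂ are sections of Sym³ω⊗(det ω)⁻¹, holomorphic off H₁ and invariant under the level subgroup.

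They are regular at a general point of a cusp of divisibility one. There Mumford's degeneration is a ℙ¹-bundle over an elliptic curve E, with two sections glued. The three theta series, divided by Q^{1/8}, tend to

exp(w/2)·h_i(z+u) + exp(−w/2)·h_i(z−u),

where the h_i embed E as a plane cubic. For general u these have no common zero, so the limit is admissible. The polarization identifies R¹𝒪 of this family with the dual of the canonical extension of ω.

By Hartogs' theorem, c₁ and c₂ are regular along such a cusp wherever it avoids the closure of H₁. By Lemma 5, their pullbacks extend over B. They give a point c ∈ 𝒞, and by Lemma 10, X_c is locally isomorphic to X over B₀.

The scheme X_c is Gorenstein with trivial dualizing sheaf, because its algebra has a nondegenerate trace form with values in ω_{B×Π}. It is integral, being flat over B×Π and integral over B₀.

Over B₀, a generator of its dualizing sheaf and the form σ² on X both correspond to constant sections of ω_B⊗det T_B. So the generator has finite L² norm and extends to any resolution. Hence X_c is normal with canonical singularities, and it is not uniruled.

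By [KLSV], a non-uniruled component of a projective degeneration of hyperkähler manifolds is birational to a manifold of the same deformation type. A ℚ-factorial terminalization Z of X_c is thus a minimal model of a Kum₂ manifold. It is smooth by [Na] (see also [GLR, §6]), and of Kum₂ type by [Hu].

Finally, suppose that M has type (1,3) on the fibres of X. The Heisenberg group acts on H⁰(M⊗f\*𝒪(k)). For large k, choose a three-dimensional irreducible subrepresentation that is nonzero on the general fibre. It defines an equivariant rational map X ⇢ B×Π, which restricts to the maps used above. So X is birational to X_c. ∎

### End of the proof

It remains to find a model that has such a line bundle. We use the form q/√3, which on Z is the usual Beauville–Bogomolov form. Let l_Z be the class of the fibration Z → B. Then

l_Z^⊥/l_Z ≅ U⊕U⊕ℤδ, with δ² = −6.

Let R be the span of the vertical prime divisors in this lattice. It is negative definite. Restriction identifies R^⊥⊗ℚ with W₂H¹(B₀,V_ℚ) = Tr(X). So R has rank 7−b ≤ 2.

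**The lattice R^⊥ contains U.** A prime exceptional divisor in Kum₂ type is proportional to a class w of square −6 and divisibility 3 or 6 [Yo]. Such a class is congruent to ±δ modulo 3. There is nothing to prove if R = 0.

If R has rank one, Eichler's criterion moves w to δ or to 3(u₁+u₂) ± 2δ, where u₁, u₂ is the standard basis of the first U. Then w is orthogonal to the second U.

If R has rank two, choose two independent such classes with w₁ ≡ w₂ modulo 3. Since (w₁−w₂)/3 has even square and |w₁·w₂| < 6, we get w₁·w₂ = 3. So w₁ and (w₁−w₂)/3 span A₂(−1). This is an orthogonal summand, because all pairings with w₁ are divisible by 3. Its complement is even of signature (2,1) and determinant −2, so it is U⊕⟨2⟩.

**This hyperbolic plane transfers to X.** Let B° be B minus a sufficiently large finite set, and let j: B₀ → B°. By [KV], Z has local sections over B°. Over a general disc transverse to Δ, the families Z and X are therefore bimeromorphic. So their singular fibres have the same torsion-free H₁.

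As in Lemma 3, a class in R^⊥ then vanishes on every fibre over B°. It defines an element of H¹(B°,j_\*V\*) = H¹(B°,R¹f_\*ℤ). The Leray differential for X sends this element to H³(B°,ℤ). That differential vanishes rationally, and the group is torsion free. So the element lifts to H²(f⁻¹B°,ℤ) = H²(X,ℤ).

The form is preserved, because on both sides it is computed by the cup product on H¹(ℓ,j_\*V\*).

Thus H²(X,ℤ) contains isotropic classes l′ and m′ with ∫l′²m′² = 6. Take a model of l′ with NS_ℚ = ⟨l′,m′⟩. There m′ is the class of a line bundle of type (1,3) on the fibres. By Lemma 12, this model is birational to a manifold of Kum₂ type. By [Hu], **X is of Kum₂ type**. Together with §3, this proves the Theorem. ∎

## References

- [Ba] B. Bakker, *A short proof of a conjecture of Matsushita*.
- [BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd edition.
- [Ca] G. Casnati, *The cover associated to a (1,3)-polarized bielliptic abelian surface and its branch locus*.
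- [DHMV] O. Debarre, D. Huybrechts, E. Macrì, C. Voisin, *Computing Riemann–Roch polynomials and classifying hyper-Kähler fourfolds*, arXiv:2201.08152.
- [Di] E. Dias, *Construction of algebraic covers*.
- [EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.
- [GLR] D. Greb, C. Lehn, S. Rollenske, *Lagrangian fibrations on hyperkähler manifolds: on a question of Beauville*.
- [GPY] V. Gritsenko, C. Poor, D. Yuen, *Borcherds products everywhere*, arXiv:1312.6332.
- [GSZ] V. Gritsenko, N.-P. Skoruppa, D. Zagier, *Theta blocks*, arXiv:1907.00188.
- [Gu] D. Guan, *On the Betti numbers of irreducible compact hyperkähler manifolds of complex dimension four*, Math. Res. Lett. 8 (2001).
- [HO] J.-M. Hwang, K. Oguiso, *Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration*, Amer. J. Math. 131 (2009).
- [HT] B. Hassett, Y. Tschinkel, *Hodge theory and Lagrangian planes on generalized Kummer fourfolds*.
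- [Hu] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999).
- [HX] D. Huybrechts, C. Xu, *Lagrangian fibrations of hyperkähler fourfolds*.
- [Ka] K. Kawatani, *On the birational geometry for irreducible symplectic 4-folds related to the Fano schemes of lines*, arXiv:0906.0654.
- [KLSV] J. Kollár, R. Laza, G. Saccà, C. Voisin, *Remarks on degenerations of hyper-Kähler manifolds*, Ann. Inst. Fourier 68 (2018).
- [KOS] Y. Kim, K. Oguiso, E. Shinder, *Obstructions for codimension one multiple fibers of Lagrangian and Calabi–Yau fibrations*, arXiv:2608.10102.
- [KV] L. Kamenova, M. Verbitsky, *Lagrangian fibrations on hyperkähler manifolds have no multiple fibers in codimension one*, arXiv:2609.14804.
- [Ma] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005); *On deformations of Lagrangian fibrations*.
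- [Na] Y. Namikawa, *On deformations of ℚ-factorial symplectic varieties*, J. reine angew. Math. 599 (2006).
- [Ni] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*.
- [P1] *Hyperkähler fourfolds with b₂ = 23 are of K3^[2] type*, arXiv:2612.04197.
- [P2] *A linear bound for the second Betti number of hyperkähler manifolds*, arXiv:2611.39840.
- [Ro] E. Rocchi, *The Hesse pencil variety*, arXiv:2510.16417.
- [Sa] J. Sawon, *On the discriminant locus of a Lagrangian fibration*, Math. Ann. 341 (2008).
- [Yo] K. Yoshioka, *Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface*.
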